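\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\E{\mathcal{E}}
\def\e{\varepsilon}
\def\oG{\overline{G}}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{defi}[thm]{\bf Definition}
\newenvironment{pf}[1][Proof]{\smallskip\noindent{\bf #1.}\ }{\hfill$\Box$\medskip}

\begin{document}
\title{Spreading speeds in one-dimensional heterogeneous media\\
without the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded vector-valued solutions of
$|\partial_tu-\L u|\le K|u|^{1+\delta}$, where
$\L=a(x)\partial_{xx}+q(x)\partial_x+c(x)$ has bounded, uniformly continuous
coefficients and no net drift. The medium is otherwise arbitrary, the solution
has no sign, and the nonlinearity has no monotonicity. We prove that every
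nonzero solution which initially vanishes on a right half-line has an upper
spreading speed at least equal to a number $w_0$ determined by $\L$. This number
is not smaller than the lower bound of Berestycki and Nadin for positive KPP
solutions, and it is the Freidlin--G\"artner speed in ergodic media. For
dissipative nonlinearities we obtain the exact speed of all localized solutions
in periodic, almost periodic and random media. This applies to Ginzburg--Landau
equations with real diffusion. The maximum principle is replaced by a
monotonicity formula, in the space variable, for the time frequency of the
solution.
\end{abstract}

\noindent{\bf Key-words:} Spreading speeds, Heterogeneous media, Marginal
stability, Ginzburg--Landau equations, Frequency function, Weyl solutions,
Unique continuation.

\smallskip
\noindent{\bf AMS classification.} Primary: 35B40, 35K57. Secondary: 35B60,
35Q56, 34B20.

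\section{Introduction}

This paper is about the speed at which the unstable state $0$ is invaded in the
problem
\begin{equation}\label{cauchy}
\partial_tu-a(x)\partial_{xx}u-q(x)\partial_xu=c(x)u+g(t,x,u),
\qquad u(0,\cdot)=u_0 .
\end{equation}
The unknown takes values in $\R^N$, the datum vanishes for $x>0$, and $g$ is any
term which is superlinear at $u=0$. A typical example is the Ginzburg--Landau
equation, or $\lambda$--$\omega$ system,
\begin{equation}\label{GL}
\partial_tu=\partial_x\big(a(x)\partial_xu\big)+c(x)u-\big(1+i\beta(x)\big)|u|^2u,
\qquad u\in\mathbb{C},
\end{equation}
which models oscillatory invasions \cite{Sh}. As in \cite{BN}, the upper
spreading speed of a solution is
\begin{equation}\label{wstar}
w^*[u]:=\inf\Big\{w>0,\ \lim_{t\to+\infty}\sup_{x\ge wt}|u(t,x)|=0\Big\}.
\end{equation}

For positive scalar solutions of KPP equations the speed is governed by the
linearization at $0$. It equals $2\sqrt{ac}$ for constant coefficients and
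$q=0$ \cite{KPP,AW}. Freidlin and G\"artner \cite{FG} computed it in periodic
and random media. For arbitrary coefficients, Berestycki and Nadin \cite{BN}
enclosed it between two numbers $\underline w\le\overline w$ built from
generalized principal eigenvalues. They showed that these numbers coincide in
periodic, almost periodic and stationary ergodic media, and they treated higher
dimensions in \cite{BN2}. All the lower bounds in this theory rest on positivity.

The linear prediction is expected to hold far more generally. According to the
marginal stability conjecture \cite{DL,vS}, a localized disturbance of an
unstable state either spreads at the linear speed or is pushed faster by the
nonlinearity. Without positivity, the rigorous results known to us concern
homogeneous media and are of two kinds. Collet and Eckmann \cite{CE} proved
upper bounds on the speed. Other works prove convergence to a front for data
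close to it \cite{BK}, or for open classes of steep data under spectral
hypotheses \cite{AS}. We refer to \cite{AHS} for a survey. These results do not
say that \emph{every} localized disturbance keeps up with the linear speed.

Three difficulties stand in the way of such a statement.
\begin{itemize}
\item Slow fronts exist. The equation $\partial_tu=\partial_{xx}u+u-u^3$ has
travelling waves of every speed in $(0,2)$, with oscillating tails. One must show
that the nonlinearity cannot build such a tail out of a localized datum.
\item The nonlinear term cannot simply be regarded as a small potential.
Bounded complex potentials can move a solution to higher and higher frequencies,
as Meshkov's example \cite{Me} shows for elliptic equations.
\item In a heterogeneous medium there is no dispersion relation. The speed may
even be set by rare favourable regions, and one must show that the solution
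cannot cancel out in all of them.
\end{itemize}

We overcome these difficulties for all equations with a real scalar linear part
and no net drift. We take the Laplace transform in time and regard $x$ as the
evolution variable. In any medium, the solutions of the linear equation decay
faster in $x$ when their time frequency is higher, so the mean frequency
decreases with $x$. A nonlinear inequality of Hardy type shows that this remains
true as long as $u$ is small. The leading edge is therefore forced to stop
oscillating.

Monotone frequencies are classical in unique continuation \cite{AN,Al,Po,EKPV}.
The idea that an analytic function of the Laplace variable constrains the front
appears, for the homogeneous Fisher--KPP equation, in work of J.~Berestycki,
Brunet and Derrida \cite{BBD}. Decaying solutions of the linearized equation
have long been used to study positive fronts \cite{FG,Zl,NR,LXZZ}. To our
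knowledge, the frequency formula and the Hardy inequality of Section
\ref{s:freq} are new.

\section{Statement of the results}

\subsection{Hypotheses}

Let $\L\phi=a\phi''+q\phi'+c\phi$, where $a,q,c$ are real, bounded and uniformly
continuous, and $\inf_\R a>0$. We assume that there is no net drift:
\begin{equation}\label{nodrift}
\sup_{x\in\R}\Big|\int_0^x\frac qa\Big|<\infty .
\end{equation}
This covers both $q\equiv0$ and the divergence form $q=a'$. Set
$P=\exp\int_0^xq/a$ and $r=P/a$. These functions lie between two positive
constants, and $\L\phi=r^{-1}(P\phi')'+c\phi$.

Let $\|\cdot\|_x$ be the norm of $L^2((x,\infty),r\,dy)$. Let $H_x$ be the
self-adjoint realization of $\L$ in this space with a Dirichlet condition at $x$,
and let $\Lambda_x$ be the top of its spectrum. As $x\to+\infty$, $\Lambda_x$
decreases to a limit $\Lambda$, which is the top of the essential spectrum of
every $H_x$. For this and the other facts on Sturm--Liouville operators used
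below, see \cite{Te}. We assume that $0$ is unstable at infinity:
\begin{equation}\label{unstable}
\Lambda>0 .
\end{equation}
This holds if $\liminf_{x\to+\infty}c(x)>0$, and hence under the hypothesis
$\liminf(4ac-q^2)>0$ of \cite{BN}.

\begin{defi}
Fix $K>0$ and $\delta\in(0,1]$. A {\bf localized solution} is a bounded function
$u:(0,\infty)\times\R\to\R^N$, not identically zero and of class
$W^{1,2}_{p,\rm loc}$ for all $p<\infty$, such that
\begin{equation}\label{ineq}
|\partial_tu-\L u|\le K|u|^{1+\delta}\quad\hbox{almost everywhere,}
\end{equation}
and $u(t,x)\to0$ as $t\to0$, locally uniformly in $x>0$. It is {\bf dissipative}
if moreover $u\cdot(\partial_tu-\L u)\le0$.
\end{defi}

\subsection{The main tool: Weyl solutions}

If $\gamma$ is not real, or if $\gamma>\Lambda$, the equation
$\L\phi=\gamma\phi$ has a nonzero solution $\phi_\gamma$ which is square
integrable near $+\infty$. It is unique up to a factor. It does not vanish at $x$
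when $\gamma$ is outside the spectrum of $H_x$. For real $\gamma>\Lambda$ we take
it positive for large $x$, and we define
\begin{equation}\label{w0}
\mu(\gamma):=\limsup_{x\to+\infty}\Big(-\frac1x\ln\phi_\gamma(x)\Big),
\qquad w_0:=\inf_{\gamma>\Lambda}\frac{\gamma}{\mu(\gamma)} .
\end{equation}
We say that the medium \emph{has a Lyapunov exponent} if this upper limit is a
limit for every $\gamma>\Lambda$.

We recall the speeds of \cite{BN}. Let $\mathcal A_R$ be the set of positive
$\varphi\in C^1([R,\infty))\cap C^2((R,\infty))$ such that $\varphi'/\varphi$ is
bounded and $x^{-1}\ln\varphi(x)\to0$ at $+\infty$. Let $\underline H(p)$ be the
supremum of the numbers $\lambda$ such that
$\L(e^{px}\varphi)\ge\lambda e^{px}\varphi$ in $(R,\infty)$ for some $R$ and some
$\varphi\in\mathcal A_R$. Let $\overline H(p)$ be the infimum of those for which
the reverse inequality can be satisfied. Then
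$$\underline w=\inf_{p>0}\frac{\underline H(-p)}p,\qquad
\overline w=\inf_{p>0}\frac{\overline H(-p)}p .$$

\begin{prop}\label{p:w0}
One has $0<w_0<\infty$ and $\underline w\le w_0$.
\end{prop}

\subsection{Statement of the results}

The main result requires nothing more on the medium or on the nonlinearity.

\begin{thm}\label{t:main}
Assume (\ref{nodrift}) and (\ref{unstable}), and let $u$ be a localized solution.
There exists $\e_0>0$, depending only on $\L$, $K$, $\delta$ and $\|u\|_\infty$,
such that
$$\limsup_{t\to+\infty}\ \sup_{x\ge wt}|u(t,x)|\ge\e_0
\qquad\hbox{for all }w\in(0,w_0).$$
In particular $w^*[u]\ge w_0\ge\underline w$.
\end{thm}

Equality cannot hold in general, since pushed fronts exist. It does hold for
dissipative solutions in the usual classes of media.

\begin{thm}\label{t:diss}
If $u$ is also dissipative, then $\underline w\le w_0\le w^*[u]\le\overline w$.
If in addition the medium has a Lyapunov exponent, then $w^*[u]=w_0$.
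\end{thm}

Definition (\ref{wstar}) only involves a sequence of times. Our last result
locates the front at all large times. Let
$$X_\e(T):=\sup\{x,\ |u(t,x)|\ge\e\hbox{ for some }t\le T\}.$$

\begin{thm}\label{t:all}
Assume (\ref{nodrift}) and (\ref{unstable}). Assume also that the medium has a
Lyapunov exponent and that the infimum in (\ref{w0}) is attained. Then, for every
localized solution $u$, either $w^*[u]>w_0$, or
$$\lim_{T\to+\infty}\frac{X_\e(T)}T=w_0\qquad\hbox{for all small }\e>0 .$$
The second alternative holds whenever $u$ is dissipative.
\end{thm}

The linear part cannot be replaced by an arbitrary cooperative system. For
$\partial_tu=\partial_{xx}u+Bu-|u|^2u$ with
$B=\big(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\big)$, data parallel to
$(1,-1)$ spread at speed $2$, whereas the linear speed is $2\sqrt3$. We do not
treat a net drift or complex diffusion. We also do not know whether Theorem
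\ref{t:all} holds when the infimum in (\ref{w0}) is not attained.

\subsection{Derivation of earlier results}

\subsubsection*{Homogeneous and periodic coefficients}

If $a\equiv1$, $q\equiv0$ and $c$ is constant, then
$\mu(\gamma)=\sqrt{\gamma-c}$ and $w_0=2\sqrt c$. For periodic coefficients,
$\mu$ is a Floquet exponent which vanishes at $\Lambda$, so the infimum in
(\ref{w0}) is attained. All three theorems apply, and they recover the speed of
the leading edge found in \cite{AW,FG} for positive solutions.

\subsubsection*{Almost periodic and random stationary ergodic coefficients}

Such media have a Lyapunov exponent, almost surely in the random case, and
(\ref{w0}) is the formula of Freidlin and G\"artner \cite{FG,Zl,NR}. Theorems
\ref{t:main} and \ref{t:diss} apply whether or not the infimum is attained. The
condition that it be attained corresponds to the velocity condition of \cite{CD}.
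Theorem \ref{t:diss} also gives $w^*[u]=w_0$ in the asymptotically almost
periodic media of \cite{BN}, where $\underline w=\overline w$.

\subsection{Applications to further frameworks}

\subsubsection*{Ginzburg--Landau equations}

Let $\beta$ be real and bounded. Solutions of (\ref{GL}) with bounded data are
bounded and dissipative. Hence, in a periodic, almost periodic or ergodic medium,
\emph{every} nonzero bounded datum with compact support spreads at the speed
$w_0$, whatever $\beta$ is and whatever happens behind the front. In the random
case the exceptional set of media depends neither on the datum nor on $\beta$.
The same holds for sign-changing or vector-valued solutions of
$\partial_tu=\L u-|u|^2u$.

\subsubsection*{Systems near an unstable focus}

Consider a two-component system
$\partial_tv=\partial_x(a(x)\partial_xv)+h(v)$ with $h$ of class $C^2$. Assume
that $h(v_*)=0$ and that $Dh(v_*)$ has eigenvalues $c\pm i\Omega$ with $c>0$ and
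$\Omega\neq0$. This is the situation of a predator--prey model with an unstable
coexistence state. In a suitable complex coordinate,
$u=e^{-i\Omega t}(v-v_*)$ satisfies (\ref{ineq}) if $v$ is bounded. Thus no
localized disturbance of $v_*$ which stays bounded can spread more slowly than
$w_0$.

\section{Properties of the frequency function}\label{s:freq}

We write $\gamma=\sigma+i\tau$ and
$$G=G(\tau):=(1+\tau^2)^{1/4},\qquad
\omega=\omega(\tau):=\frac{\tau^2}{1+\tau^2}.$$
The letters $C$ and $\kappa$ denote large and small positive constants which may
change from line to line. A constant is \emph{structural} if it only depends on
upper bounds for $a$, $1/a$, $|q|$, $|c|$ and the supremum in (\ref{nodrift}).
We take $0\le\sigma\le2$. Any other bounded range would do, with other constants.

\subsection{Decay of the Weyl solutions}

If $(\gamma-\L)U=F$ in $(x,x+h)$ and $h^2(1+|\gamma|)\le4$, then
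\begin{equation}\label{local}
|U(x)|^2+h^2|U'(x)|^2\le
C\Big(\frac1h\int_x^{x+h}|U|^2+h^3\int_x^{x+h}|F|^2\Big)
\end{equation}
with $C$ structural. Indeed, after rescaling to the unit interval the equation
has bounded coefficients. In particular (\ref{local}) holds for $0<h\le1/G$.

For $\tau\ne0$ or $\sigma>\Lambda_x$, define the local decay rate
$$Q(x,\gamma):=\frac{r(x)|\phi_\gamma(x)|^2}{\|\phi_\gamma\|_x^2}
=-\partial_x\ln\|\phi_\gamma\|_x^2 .$$

\begin{lem}\label{l:Q}
There are structural constants such that $\kappa\omega G\le Q\le CG$, and such
that $Q-\kappa G$ is a nondecreasing function of $|\tau|$. If $\sigma>\Lambda_R$,
then for all $x\ge R$
\begin{equation}\label{Qreal}
\kappa_\sigma\le Q(x,\sigma)\le Q(x,\gamma)\le Q(x,\sigma)+C_\sigma(G-1),
\end{equation}
with constants which are locally uniform in $\sigma$.
\end{lem}

\begin{pf}
Normalize $\phi_\gamma(x)=1$. The upper bound is (\ref{local}) with $h=1/G$.
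Multiply the equation by $r\overline{\phi_\gamma}$, integrate and take imaginary
parts. With (\ref{local}) this gives
$|\tau|\,\|\phi_\gamma\|_x^2\le P(x)|\phi_\gamma'(x)|\le CG^{3/2}\|\phi_\gamma\|_x$,
which is the lower bound.

Next, $\phi_\gamma=(i-H_x)(\gamma-H_x)^{-1}\phi_i$. By the spectral theorem there
is a positive measure $\rho_x$ on $(-\infty,\Lambda_x]$ such that
\begin{equation}\label{stieltjes}
\frac1{Q(x,\gamma)}=\int\frac{d\rho_x(\zeta)}{(\sigma-\zeta)^2+s},
\qquad s=\tau^2 .
\end{equation}
By the Cauchy--Schwarz inequality, $Q$ is the infimum of
$\int((\sigma-\zeta)^2+s)\psi^2d\rho_x$ over the real $\psi$ with
$\int\psi\,d\rho_x=1$. Hence $Q$ is increasing and concave in $s$. The two bounds
on $Q$ give a structural $n$ such that $Q$ increases by at least $G$ between $s$
and $s+n(1+s)$. By concavity,
$\partial_sQ\ge G/(n(1+s))=(4/n)\,\partial_sG$.

Lastly, if $\sigma>\Lambda_R$, (\ref{stieltjes}) gives
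$Q(x,\gamma)\le\big(1+\tau^2(\sigma-\Lambda_R)^{-2}\big)Q(x,\sigma)$. Taking
$\tau=1$ yields the first inequality in (\ref{Qreal}). The last one follows from
this bound if $|\tau|\le1$, and from $Q\le CG$ if $|\tau|\ge1$.
\end{pf}

As $|\phi_\gamma(x)|^2=Q\|\phi_\gamma\|_x^2/r$, we get for $R\le x\le y$, locally
uniformly in ${\rm Re}\,\gamma>\Lambda_R$,
\begin{equation}\label{phiQ}
\ln\frac{|\phi_\gamma(y)|^2}{|\phi_\gamma(x)|^2}
=-\int_x^yQ(\cdot,\gamma)+O(1).
\end{equation}

\begin{pf}[Proof of Proposition \ref{p:w0}]
By (\ref{local}), (\ref{Qreal}) and (\ref{phiQ}), we have
$0<\mu(\gamma)\le C\sqrt{1+\gamma}$ for $\gamma>\Lambda$. Hence $0<w_0<\infty$.
If $\lambda>\gamma>\Lambda_x$, then (\ref{stieltjes}) and Lemma \ref{l:Q} give
$Q(x,\lambda)\ge Q(x,\gamma+i(\lambda-\gamma))\ge Q(x,\gamma)+\kappa$, with
$\kappa$ independent of $x$. So $\mu$ is strictly increasing.

Let $\gamma>\Lambda$ and $p=\mu(\gamma)$. It suffices to show that
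$\underline H(-p)\le\gamma$. If not, there are $\lambda>\gamma$, a large $R$ and
$\varphi\in\mathcal A_R$ such that $\psi=e^{-px}\varphi$ satisfies
$\L\psi\ge\lambda\psi$ in $(R,\infty)$. The function
$\tilde\phi=\phi_\lambda\int_R^xdy/(P\phi_\lambda^2)$ solves
$\L\tilde\phi=\lambda\tilde\phi$ and tends to $+\infty$. For $\eta>0$, the ratio
$\psi/(\phi_\lambda+\eta\tilde\phi)$ tends to $0$ and is a subsolution of an
equation without zeroth order term. It is therefore maximal at $R$. Letting
$\eta\to0$ gives $\psi\le C\phi_\lambda$. Hence $\mu(\lambda)\le p=\mu(\gamma)$,
a contradiction.
\end{pf}

\subsection{A differential inequality for the frequency}

Let $v$ be $\R^N$-valued, with
$e^{-\sigma t}v\in W^{1,2}_2(\R\times(x_1,\infty))$. Let
$U(x,\gamma)=\int_\R e^{-\gamma t}v(t,x)\,dt$. Then $F:=(\gamma-\L)U$ is the
transform of $\partial_tv-\L v$. For $x>x_1$ we set
$$J:=\|U(\cdot,\gamma)\|_x^2,\qquad f:=\|F(\cdot,\gamma)\|_x,\qquad
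z:=\sqrt{\omega J},$$
$$Y(x,\sigma):=\int_\R J\,d\tau,\qquad Z(x,\sigma):=\int_\R z^2d\tau,\qquad
\varrho(x,\sigma)^2:=\frac1Z\int_\R f^2d\tau .$$
By Plancherel's formula,
$Y=2\pi\int_x^\infty\!\int_\R e^{-2\sigma t}|v|^2\,dt\,r\,dy$. When $Z>0$, let
$\nu$ be the probability measure $z^2d\tau/Z$. Our {\bf frequency function} and
its variance are
$$\oG(x,\sigma):=\int G\,d\nu,\qquad V(x,\sigma):=\int(G-\oG)^2d\nu .$$
Define $\tau_0>0$ by $G(\tau_0)=\oG$. Primes on these quantities denote
derivatives in $x$. We will often use the following fact: for $A\ge1$,
\begin{equation}\label{YZ}
\sup_\tau J\le AY\quad\Longrightarrow\quad Y\le CA^2Z .
\end{equation}
It holds because the set $|\tau|\le1/(4A)$ then carries at most half of $Y$.

\begin{lem}\label{l:ode}
Wherever $Z>0$ one has, with structural constants,
\begin{gather}
\Big|\frac{Z'}Z+\int Q\,d\nu\Big|\le C(\varrho+\varrho^2),\label{odeZ}\\
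\oG'\le-\kappa V+C\varrho^2/\oG^2 .\label{odeG}
\end{gather}
\end{lem}

\begin{pf}
Let $D:=-\partial_xz^2=\omega r(x)|U(x)|^2$. In $(x,\infty)$ we have
$U=U(x)\phi_\gamma/\phi_\gamma(x)+(\gamma-H_x)^{-1}F$, and the resolvent has norm
at most $1/|\tau|$. Hence $|\sqrt{D/Q}-z|\le f/G^2$, and so
\begin{equation}\label{D1}
|D-Qz^2|\le C\Big(\frac{zf}G+\frac{f^2}{G^3}\Big).
\end{equation}
Integrating in $\tau$ gives (\ref{odeZ}). From (\ref{local}) we also have
\begin{equation}\label{D2}
D\le C(z^2/h+h^3f^2)\qquad\hbox{for }0<h\le1/G .
\end{equation}

Let $Q_0=Q(x,\sigma+i\tau_0)$. As $\int(G-\oG)z^2d\tau=0$, we have
$Z\oG'=-\int(G-\oG)(D-Q_0z^2)\,d\tau$. Thus (\ref{odeG}) follows from the
pointwise inequality
\begin{equation}\label{point}
(G-\oG)(D-Q_0z^2)\ge\kappa(G-\oG)^2z^2-Cf^2/\oG^2 .
\end{equation}
To prove it, let $\theta\le1/2$ be a small structural constant.

\smallskip\noindent{\bf First case: $G<\theta\oG$.} Then $\oG>2$, so
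$Q_0\ge\kappa\oG$. Apply (\ref{D2}) with $h=1/(\theta\oG)$. If $\theta$ is small
enough, we get $Q_0z^2-D\ge\frac\kappa2\oG z^2-Cf^2/\oG^3$. Multiplying by
$\oG-G\in(0,\oG)$ gives (\ref{point}).

\smallskip\noindent{\bf Second case: $G\ge\theta\oG$.} Lemma \ref{l:Q} gives
$(G-\oG)(Q-Q_0)\ge\kappa(G-\oG)^2$. Since $|G-\oG|\le G/\theta$, (\ref{D1}) and
Young's inequality give
$$|G-\oG|\,|D-Qz^2|\le\frac\kappa2(G-\oG)^2z^2+Cf^2/G^2 .$$
As $G\ge\theta\oG$, (\ref{point}) follows.
\end{pf}

A first consequence is a unique continuation property. It is classical for
smooth $a$, and we include a proof because $a$ is only continuous here.

\begin{lem}\label{l:uc}
A localized solution does not vanish identically in
$(0,\infty)\times(x_2,\infty)$, for any $x_2\in\R$.
\end{lem}

\begin{pf}
Assume that it does. Choose $0<t_1<t_2$ and $x_1<x_2$ such that $u\not\equiv0$ in
$(t_1,t_2)\times(x_1,x_2)$. Let $\chi(t)=\exp(-(t-t_1)^{-2}(t_2-t)^{-2})$ in
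$(t_1,t_2)$ and $\chi=0$ elsewhere. Then $|\chi'|\le C\chi(1+|\ln\chi|)^{3/2}$.
Take $v=\chi u$ and $\sigma=1$. As $v$ has bounded support in time, $J\le CY$,
and so $Y\le CZ$ by (\ref{YZ}).

As long as $Z>0$, set $\xi(x)=1+\ln(Z(x_1)/Z(x))\ge1$. Where $\chi\ge e^{-\xi}$
we have $|\chi'u|\le C\xi^{3/2}|v|$. Elsewhere $|\chi'u|^2\le Ce^{-\xi}\le CZ$.
With (\ref{ineq}) this gives $\varrho^2\le C\xi^3$. Then (\ref{odeG}) gives
$(\oG^3)'\le C\xi^3$, and (\ref{D2}) with $h=1/(G+\xi)$ gives
$\xi'\le C(\oG+\xi)$. By Gronwall's lemma, $\oG^3+\xi^3$ stays bounded up to
$x_2$. This contradicts $Z(x_2)=0$.
\end{pf}

\subsection{A nonlinear Hardy inequality and the monotonicity formula}

To use (\ref{odeG}) we must bound the nonlinear term by the \emph{variance} of
the frequency. The next lemma does so. It says that a bounded function
concentrated near three frequencies is small where it matters for the
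weight $e^{-\sigma t}$.

\begin{lem}\label{l:hardy}
Let $0<\sigma_-\le\sigma\le2$ and $\tau_0\in\R$. Let $g:\R\to\R^N$ be bounded,
with $e^{-\sigma t}g\in L^2$, and let $\hat g(\gamma)=\int e^{-\gamma t}g\,dt$.
Then
$$\int e^{-2\sigma t}|g|^{2+2\delta}dt\le C\|g\|_\infty^{2\delta}
\int\omega(\tau)\,\omega(\tau-\tau_0)\,\omega(\tau+\tau_0)\,
|\hat g(\sigma+i\tau)|^2d\tau,$$
where $C$ only depends on $\sigma_-$ and $\delta$.
\end{lem}

\begin{pf}
We may assume that $\|g\|_\infty=1$. For $\theta\in\R$, let
$$S_\theta\psi(t)=\psi(t)-\int_0^\infty e^{-(1+i\theta)s}\psi(t+s)\,ds .$$
This is a Fourier multiplier whose symbol has squared modulus
$\omega(\tau-\theta)$. It preserves the class of functions which are
$O(e^{-\sigma t})$ on $\R$. On this class its inverse is
$\psi\mapsto\psi+\int_0^\infty e^{-i\theta s}\psi(\cdot+s)\,ds$.

Let $\psi=e^{-\sigma t}g$ and $b=S_0S_{\tau_0}S_{-\tau_0}\psi$. The integral on
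the right-hand side of the lemma is $2\pi\|b\|_2^2$. We have
$|b|\le8e^{-\sigma t}$ and
$$|\psi(t)|\le|b(t)|+C\int_0^\infty(1+s)^2|b(t+s)|\,ds .$$
In particular $b\not\equiv0$. A translation of $g$ multiplies both sides of the
desired inequality by the same factor, which can be any positive number. So we
may assume that $\|b\|_2=1$, and we must bound $\int|\psi|^2|g|^{2\delta}$ by a
constant.

For $t>0$ the integrand is at most $e^{-2\sigma t}$. For $t<0$ we have
$|\psi|\le|b|+C(1+|t|)^3$ and $|g|=e^{\sigma t}|\psi|\le1$. Hence
$$|\psi|^2|g|^{2\delta}\le2|b|^2
+C(1+|t|)^6e^{2\delta\sigma t}\big(|b|+(1+|t|)^3\big)^{2\delta}.$$
As $|b|^{2\delta}\le1+|b|^2$, the integral of this over $t<0$ is bounded.
\end{pf}

We call $v:\R\times(x_1,\infty)\to\R^N$, with $x_1\ge1$, {\bf admissible} if:
\begin{itemize}
\item $v=0$ for $t<0$, and $|v|\le C\min(1,e^{Ct-x})$;
\item $v$ is uniformly Lipschitz in $x$ and uniformly $\frac12$-H\"older in $t$;
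\item $e^{-\sigma t}v\in W^{1,2}_2(\R\times(x_1,\infty))$ for all $\sigma>0$.
\end{itemize}
We consider admissible functions satisfying
\begin{equation}\label{ineqE}
|\partial_tv-\L v|\le K|v|^{1+\delta}+E(t,x),
\end{equation}
where $E$ will come from a cut-off, and we set
$\E(x,\sigma):=\int_x^\infty\!\int_\R e^{-2\sigma t}E^2\,dt\,dy$.

\begin{prop}\label{p:mono}
For each $\sigma_-\in(0,1]$ there is $\e_*(\sigma_-)>0$, depending only on
$\sigma_-$, $\delta$ and the structural bounds, with the following property. If
$K\|v\|_\infty^\delta\le\e_*(\sigma_-)$ and $\sigma\in[\sigma_-,2]$, then
wherever $Z>0$
\begin{equation}\label{mono}
\oG'\le-\kappa V+C\E/Z,\qquad\varrho^2\le C\min(1,\oG^2V)+C\E/Z .
\end{equation}
\end{prop}

\begin{pf}
We claim that $\omega(\tau-\tau_0)\omega(\tau+\tau_0)\le C\oG^2(G-\oG)^2$. This
is clear if $G\ge2\oG$. Otherwise
$|\tau^2-\tau_0^2|=|G^4-\oG^4|\le15\oG^3|G-\oG|$, while the left-hand side is at
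most $(\tau^2-\tau_0^2)^2/\oG^4$. This proves the claim.

Apply Lemma \ref{l:hardy} to $v(\cdot,y)$ for each $y>x$, with
$\tau_0=\tau_0(x)$, and integrate in $y$. We obtain
$\varrho^2\le C\e_*^2\min(1,\oG^2V)+C\E/Z$. For small $\e_*$, the first term is
absorbed by $-\kappa V$ in (\ref{odeG}).
\end{pf}

We say that $v$ is {\bf small} if it is admissible, satisfies (\ref{ineqE}), and
$K\|v\|_\infty^\delta\le\e_*(\sigma_-)$.

\subsection{Convexity with respect to $\sigma$}

Let $v$ be admissible and $Y>0$. Then $\|v(t,\cdot)\|_x^2\le C(1+t)$. So $U$ is a
holomorphic function of $\gamma$ in $\{\sigma>0\}$ with values in $L^2$, and
$Y\le C/\sigma^2$ for $\sigma\le2$. The function
$$M(x,\sigma):=\ln Y(x,\sigma)$$
is smooth, convex and decreasing in $\sigma$. We also set
$I(x,\sigma):=Z^{-1}\int(\partial_\tau z)^2d\tau$.

Parts ii) to iv) of the next lemma are uncertainty principles: if the frequency
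is concentrated, then $M$ is very convex. Part v) says that the nonlinear term is
then negligible for larger $\sigma$.

\begin{lem}\label{l:conv}
Let $\sigma\in[\sigma_-,2]$.

i) $Z\le Y\le C(1+|M|)^2Z$.

ii) $I\le C+\partial_\sigma^2\big(\frac12\ln Z+CM\big)$.

iii) If $\oG\le B$, then $V\ge\kappa_B(\oG-1)/(1+I)$.

iv) If $0<h<\sigma$, $A\ge1$ and $\int_{|\tau|\ge h}J\,d\tau\le e^{-A}Y$, then
$$M(x,\sigma+h)+M(x,\sigma-h)-2M(x,\sigma)\ge\kappa A-C .$$

v) Fix $d>0$. If $x$ is large, $|M(x,\sigma)|\le Cx$ and
$\int_{\sigma_-}^{\sigma-d}\partial_\sigma^2M(x,\cdot)\ge A$, then
$$\int_x^\infty\!\!\int_\R e^{-2\sigma t}|v|^{2+2\delta}\,dt\,dy
\le x^Ce^{-\kappa A}\,Y .$$
\end{lem}

\begin{pf}
i) Split the integral defining $U$ at time $T$. This gives
$\sqrt J\le C\sqrt{TY}+Ce^{-\sigma T/2}$. Take $T=C(1+|M|)$ and use (\ref{YZ}).

\smallskip
ii) Let $j=\sqrt J$, and let $\Delta$ be the Laplacian in $(\sigma,\tau)$. Then
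$\Delta J=4\|\partial_\gamma U\|_x^2\ge4j_\sigma^2+4j_\tau^2$. Multiply by
$\omega$ and integrate in $\tau$. Since $\omega''\le2$ and
$(\partial_\sigma Z)^2\le4Z\int\omega j_\sigma^2$, we find
$$Z\,\partial_\sigma^2\ln Z\ge4\int\omega j_\tau^2\,d\tau-2Y .$$
With $1$ in place of $\omega$, the same computation gives
$Y\partial_\sigma^2M\ge4\int j_\tau^2$. Hence
$J\le(Y\int j_\tau^2)^{1/2}\le Y(\partial_\sigma^2M)^{1/2}$, and (\ref{YZ}) gives
$Y\le C(1+\partial_\sigma^2M)Z$. We conclude by using
$(\partial_\tau z)^2\le2\omega j_\tau^2+2J$.

\smallskip
iii) We may assume that $V\le1$. The set $\{|G-\oG|\le2\sqrt V\}$ has
$\nu$-measure at least $3/4$. On this set $|\tau^2-\tau_0^2|\le C\sqrt V$, so its
length is at most $C\sqrt V/\tau_0$. The density of $\nu$ is at most
$\|z\|_2\|\partial_\tau z\|_2/Z=\sqrt I$. Thus $V\ge\kappa\tau_0^2/I$, and
$\tau_0^2\ge\oG-1$.

\smallskip
iv) Let $2b$ be the left-hand side. Multiplying $U$ by $e^{b_0+b_1\gamma}$ with
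$b_0,b_1$ real adds an affine function to $M$. So we may assume that
$Y(x,\sigma)=1$ and $Y(x,\sigma\pm h)=e^b$. The function
$\tilde J(\gamma)=\int_0^hJ(x,\gamma+is)\,ds$ is the squared norm of a
holomorphic map, so $\ln\tilde J$ is subharmonic. It is at most $b$ in the strip
$|{\rm Re}\,\gamma-\sigma|\le h$, and at most $-A$ on the half-line
$\sigma+i[h,\infty)$. By the two-constants theorem \cite{Ra} in the slit strip,
$\ln\tilde J\le b-\theta A$ at the points $\sigma$ and $\sigma-ih$, where
$\theta>0$ is universal by scaling. But
$\tilde J(\sigma)+\tilde J(\sigma-ih)\ge1-e^{-A}\ge1/2$. Hence $b\ge\theta A-C$.

\smallskip
v) Let $\beta=2\delta/5$ and $\sigma'=\sigma/(1+\beta)$. By the uniform
regularity of $v$, for $y\ge x$,
$$|v(t,y)|^5\le C\int_y^{y+1}\!\!\int_{t-1}^t|v|^2\le Ce^{2\sigma't}Y(x,\sigma').$$
Using this for the factor $|v|^{2\delta}$, we bound the integral in v) by
$CY(x,\sigma')^{1+\beta}$. Now compare $M(x,\sigma')$ with the chord of
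$M(x,\cdot)$ over $[1/x,\sigma]$. The chord exceeds it by at least $\kappa A$,
because the Green function of this interval with pole $\sigma'$ is bounded below
on $[\sigma_-,\sigma-d]$. In the chord, the weight of $M(x,\sigma)$ is
$(1+\beta)^{-1}+O(1/x)$, and $M(x,1/x)\le C\ln x$. Therefore
$(1+\beta)M(x,\sigma')\le M(x,\sigma)+C\ln x-\kappa A$.
\end{pf}

\section{Proof of the spreading property}

\subsection{The upper bound}

We recall Kato's inequality: if $u\cdot(\partial_tu-\L u)\le k|u|^2$, then $|u|$
is a weak subsolution of $\partial_t\psi=\L\psi+k\psi$.

\begin{pf}[Proof of Theorem \ref{t:diss}]
The lower bounds are given by Theorem \ref{t:main}, which is proved below. Let
$\psi>0$ satisfy $\L\psi\le\gamma\psi$ in $(R,\infty)$, with $R>0$, $\gamma>0$
and $x^{-1}\ln\psi(x)\to-p<0$. Kato's inequality with $k=0$ and the boundedness
of $u$ give $|u|\le Ce^{\gamma t}\psi(x)$ for $x\ge R$. Hence
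$w^*[u]\le\gamma/p$. As in \cite{BN}, the choice $\psi=e^{-px}\varphi$ with
$\varphi\in\mathcal A_R$ gives $w^*[u]\le\overline w$. If the medium has a
Lyapunov exponent, the choice $\psi=\phi_\gamma$ gives $w^*[u]\le w_0$.
\end{pf}

\subsection{The truncated equation}\label{s:trunc}

Let $u$ be a localized solution. For $k\ge1$, replacing $u$ by
$u(t/k,x/\sqrt k)$ divides $c$, $K$ and $\Lambda$ by $k$, and divides $q$ and all
speeds by $\sqrt k$. The structural bounds remain valid. We can thus assume that
\begin{equation}\label{normal}
\Lambda<1\qquad\hbox{and}\qquad K\|u\|_\infty^\delta\le\e_*(1).
\end{equation}
We then define $\e_0$ by $K\e_0^\delta=\e_*(\Lambda/2)$. From now on the
constants may depend on $u$. They do not depend on $x$ and are locally uniform in
$\sigma$. A subscript $u$ or $v$ shows which function is being transformed.

Extend $u$ by $0$ for $t<0$. Kato's inequality gives $|u|\le Ce^{Ct-x}$ for
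$x>0$. By the $W^{1,2}_p$ estimates \cite{Li}, $u$ is admissible for $x>1$. By
(\ref{normal}) it is small, with $\sigma_-=1$ and $E=0$. Lemma \ref{l:uc} shows
that $Z_u>0$ for all $x$. By (\ref{mono}), $\oG_u(x,2)$ is nonincreasing, and so
$Z_u'/Z_u\ge-C$ at $\sigma=2$ by (\ref{odeZ}). Since $Y_u$ decreases in $\sigma$,
\begin{equation}\label{lower}
Y_u(x,\sigma)\ge e^{-Cx}\qquad\hbox{for }x\ge2,\quad0<\sigma\le2 .
\end{equation}
The convex functions $M_u(x,\cdot)/x$ are therefore uniformly bounded and
uniformly Lipschitz on compact subsets of $(0,2)$.

Suppose now that, for some $w>0$,
\begin{equation}\label{slow}
\limsup_{t\to+\infty}\ \sup_{x\ge wt}|u(t,x)|<\e_0 .
\end{equation}
Then $|u|\le\e_0$ in $\{x\ge x_1,\ t\le x/w\}$ if $x_1$ is large. Let $\chi$ be a
smooth nonincreasing function, equal to $1$ on $(-\infty,-1]$ and to $0$ on
$[0,\infty)$. The truncated function
$$v(t,x):=\chi(t-x/w)\,u(t,x),\qquad x>x_1,$$
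is small with $\sigma_-=\Lambda/2$. Its error term $E$ is bounded and supported
in the strip $x/w-1\le t\le x/w$. Hence
\begin{equation}\label{cut}
\E+\big(Y_v^{1/2}-Y_u^{1/2}\big)^2\le Ce^{-2\sigma x/w}.
\end{equation}

\subsection{Decay of the frequency}

In Propositions \ref{p:decay} and \ref{p:exp}, $v$ is any small function and
$\Sigma\subset[\sigma_-,2]$ is a compact interval on which the cut-off is
negligible:
\begin{equation}\label{dom}
Y\ge e^{-Cx}\quad\hbox{and}\quad\E\le e^{-\kappa x}Y
\qquad\hbox{for all large $x$ and all }\sigma\in\Sigma .
\end{equation}

\begin{prop}\label{p:decay}
Assume (\ref{dom}), and let $\Sigma'$ be a compact interval in the interior of
$\Sigma$.

a) For large $x$ one has $\oG\le C$, $\varrho\le C$ and
$\int_x^\infty\varrho^2\le C$, uniformly in $\sigma\in\Sigma$.

b) For each $\eta>0$ there is $\alpha>0$ with the following property. For all
large $X$, and all $\sigma\in\Sigma'$ outside a set of measure at most $\eta$
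which may depend on $X$, one has $\oG(x,\sigma)-1\le X^{-\alpha}$ for all
$x\ge X$.

c) For almost every $\sigma\in\Sigma$ such that $\sigma>\Lambda$, one has
$\oG(x,\sigma)\to1$ and $M(x,\sigma)=2\ln\phi_\sigma(x)+o(x)$ as $x\to+\infty$.
\end{prop}

\begin{pf}
a) By Lemma \ref{l:conv} i), $\ln Z=M+O(\ln x)$ and $\E/Z\le e^{-\kappa x}$. So
(\ref{mono}) gives $\varrho\le C$ and $\oG'\le Ce^{-\kappa x}$. As
$Q\ge\kappa(G-1)$, (\ref{odeZ}) gives $\kappa\oG\le C-Z'/Z$. Integrating over
$(X,2X)$ bounds the mean of $\oG$ on this interval, and hence bounds $\oG(2X)$.
Then (\ref{mono}) bounds the integral of $V$, and next that of $\varrho^2$.

\smallskip
b) Multiply Lemma \ref{l:conv} ii) by a smooth cut-off function of $\sigma$ and
integrate twice by parts. This gives $\int_{\Sigma'}I(x,\sigma)\,d\sigma\le Cx$.
By (\ref{mono}) and Lemma \ref{l:conv} iii),
\begin{equation}\label{gronw}
(\oG-1)'\le-\kappa\,\frac{\oG-1}{1+I}+C\E/Z .
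\end{equation}
Therefore, for $x\ge X$,
$$\oG(x,\sigma)-1\le C\exp\Big(-\kappa\int_{\sqrt X}^X\frac{dy}{1+I}\Big)
+Ce^{-\kappa\sqrt X}.$$
By Chebyshev's inequality, $\int_{\sqrt X}^X(1+I)y^{-2}dy\le C\eta^{-1}\ln X$ for
$\sigma$ outside a set of measure $\eta$. For these $\sigma$, the Cauchy--Schwarz
inequality gives $\int_{\sqrt X}^Xdy/(1+I)\ge\kappa\eta\ln X$. This proves b).

\smallskip
c) Since $\oG'\le Ce^{-\kappa x}$, the function $\oG$ has a limit as
$x\to+\infty$. By b), this limit is $1$ for almost every $\sigma$. If
$\sigma>\Lambda$, then (\ref{odeZ}) and (\ref{Qreal}) give, for large $x$,
\begin{equation}\label{rate}
-Z'/Z=Q(x,\sigma)+O(\oG-1)+O(\varrho).
\end{equation}
We conclude by integrating, using a) and (\ref{phiQ}).
\end{pf}

We can now show that the cut-off is negligible, by decreasing $\sigma$
continuously.

\begin{lem}\label{l:cont}
Assume (\ref{slow}). Let $\sigma_0\in[\Lambda,1)$ and $w'>w$ be such that
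$\mu(\sigma)\le\sigma/w'$ in $(\sigma_0,2)$. Then, in a neighbourhood of each
point of $[\sigma_0,2)$, the truncated function $v$ satisfies (\ref{dom}), and
$Y_v/Y_u\to1$ uniformly. Moreover $M_u(x,\sigma)=2\ln\phi_\sigma(x)+o(x)$ for
almost every $\sigma\in(\sigma_0,2)$.
\end{lem}

\begin{pf}
The function $m(\sigma)=\liminf_{x\to+\infty}M_u(x,\sigma)/(2x)$ is continuous in
$(0,2)$. So $S=\{\sigma\in[\sigma_0,2),\ m(\sigma)\ge-\sigma/w'\}$ is closed in
$[\sigma_0,2)$. By (\ref{lower}), $u$ itself satisfies (\ref{dom}) on $[1,2]$.
Proposition \ref{p:decay} c) gives $m=-\mu$ almost everywhere in $(1,2)$, so $S$
is not empty.

Let $\sigma_1\in S$. Since $w'>w$, (\ref{cut}) and the uniform Lipschitz bound on
$M_u/x$ show that, near $\sigma_1$, $v$ satisfies (\ref{dom}) and
$Y_v/Y_u\to1$. Apply Proposition \ref{p:decay} c) to $v$. For almost every
$\sigma>\sigma_0$ near $\sigma_1$ we get $M_u=2\ln\phi_\sigma+o(x)$, and hence
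$m(\sigma)=-\mu(\sigma)\ge-\sigma/w'$. By continuity $S$ is open in
$[\sigma_0,2)$. Thus $S=[\sigma_0,2)$.
\end{pf}

\subsection{Exponential smallness of the nonlinear term}

We now improve the algebraic decay of the frequency into an exponential bound on
the source. The argument is an iteration. A concentrated frequency makes $M$
convex. Convexity makes the source small at a slightly larger $\sigma$, where the
frequency then concentrates further. It is important that $\Sigma$ may meet the
spectrum.

\begin{prop}\label{p:exp}
Assume (\ref{dom}), and let $\Sigma'$ be a compact interval in the interior of
$\Sigma$. Then $\varrho(x,\sigma)\le e^{-\kappa x}$ for all large $x$ and all
$\sigma\in\Sigma'$.
\end{prop}

\begin{pf}
1. Fix a compact interval $\Sigma_0$ in the interior of $\Sigma$, strictly to the
left of $\Sigma'$. Let $\alpha$ be given by Proposition \ref{p:decay} b) on
$\Sigma_0$, with $\eta=|\Sigma_0|/4$. Fix an integer $n\ge\max(2,3/\alpha)$. For
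large $X$, set $h=X^{-1/(2n)}$. There is a set $S\subset\Sigma_0$ with
$|S|\ge\frac34|\Sigma_0|$ such that
$$\oG(x,\sigma)-1\le h^6\qquad\hbox{for }x\ge X,\quad\sigma\in S .$$
Divide $\Sigma_0$ into $4n$ equal intervals. The set $S$ fills at least half of
at least $2n$ of them. Among these, choose $n$ pairwise nonadjacent ones, and
call them $\Sigma_1,\dots,\Sigma_n$ from left to right. We claim that, for
$j=1,\dots,n$,
\begin{equation}\label{claim}
\int_{\Sigma_j+[-h,h]}\partial_\sigma^2M(x,\sigma)\,d\sigma\ge\kappa X^{j/n}
\qquad\hbox{for }X+\frac{j-1}nX\le x\le2X .
\end{equation}
The proposition follows from the case $j=n$, $x=2X$, together with Lemma
\ref{l:conv} i) and v) and (\ref{dom}).

\smallskip
2. The integral over $\Sigma_j$ of the second difference in Lemma \ref{l:conv}
iv) is at most $h^2=X^{-1/n}$ times the left-hand side of (\ref{claim}). So it
suffices to show, for these $x$ and for $\sigma\in S\cap\Sigma_j$, that
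\begin{equation}\label{high}
\int_{|\tau|\ge h}J\,d\tau\le e^{-A}Y,\qquad\hbox{with }A\ge\kappa X^{(j-1)/n}
\hbox{ and }A\to+\infty\hbox{ as }X\to+\infty .
\end{equation}
Let $\Theta(x)=\nu(\{|\tau|\ge h\})$. The left-hand side of (\ref{high}) is at
most $2h^{-2}\Theta Y$. By Chebyshev's inequality,
$\Theta\le C(\oG-1)/h^2\le Ch^4$. This proves (\ref{high}) for $j=1$.

\smallskip
3. Assume (\ref{claim}) for some $j<n$, and let $\sigma\in S\cap\Sigma_{j+1}$. By
Lemma \ref{l:conv} i) and v) and (\ref{dom}), we have
$\varrho\le\exp(-\kappa X^{j/n})$ for $X+(j-1)X/n\le x\le2X$.

Let $Q_1=Q(x,\sigma+ih/2)$. By Lemma \ref{l:Q}, $Q\ge Q_1+\kappa h^2$ for
$|\tau|\ge h$, and
$$\int Q\,d\nu\le Q_1+C\int_{|\tau|\ge h/2}G\,d\nu
\le Q_1+C\,\frac{\oG-1}{h^2}\le Q_1+Ch^4 .$$
Integrate (\ref{D1}) over $|\tau|\ge h$ and use (\ref{odeZ}). For large $X$ this
gives $\Theta'\le-\kappa h^2\Theta+C\varrho$. Integrating over an interval of
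length $X/n$, we obtain for $X+jX/n\le x\le2X$
$$\Theta(x)\le\exp(-\kappa X^{1-1/n})+CX\exp(-\kappa X^{j/n}).$$
As $j\le n-1$, this proves (\ref{high}) for $j+1$.
\end{pf}

\subsection{Conclusion of the proof}

\begin{pf}[Proof of Theorem \ref{t:main}]
Assume that (\ref{slow}) holds for some $w<w_0$, and let $v$ be the truncated
function.

\smallskip
1. Apply Lemma \ref{l:cont} with $\sigma_0=\Lambda$ and $w'=w_0$. Then
(\ref{dom}) holds in a neighbourhood of $\Lambda$. By Proposition \ref{p:exp},
there is $\kappa_0>0$ such that $\int f^2d\tau\le e^{-\kappa_0x}Y$ for $\sigma$
near $\Lambda$ and $x$ large.

Let $\eta>0$ be small and $B=\{\gamma\in\mathbb C,\ |\gamma-\Lambda|<2\eta\}$.
Choose $\lambda_1\in(\Lambda,\Lambda+\eta)$ and
$\lambda\in(\Lambda+4\eta,\Lambda+5\eta)$ at which the conclusion of Proposition
\ref{p:decay} c) holds. By the Lipschitz bound on $M_u/x$, if $\eta$ is small
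enough, then $Y(x,{\rm Re}\,\gamma)\le e^{\kappa_0x/2}\phi_\lambda(x)^2$ for
$\gamma\in B$ and $x$ large. The function $\partial_tv-\L v$ is supported in
$0\le t\le x/w$. Hence, by the Cauchy--Schwarz inequality in $t$,
\begin{equation}\label{Fsmall}
\int_x^{x+1}|F(y,\gamma)|\,dy\le Ce^{-\kappa x}\phi_\lambda(x)
\qquad\hbox{for }\gamma\in B,\quad x\ge R,
\end{equation}
where $R>x_1$ is so large that $\Lambda_R<\lambda_1$.

\smallskip
2. For $R\le x\le y$, let $k_\gamma(\cdot,y)$ solve $\L k=\gamma k$ with $k(y)=0$
and $P(y)k'(y)=-1$. For real $\gamma>\Lambda_R$,
$$k_\gamma(x,y)=\phi_\gamma(x)\phi_\gamma(y)\int_x^y\frac{ds}{P\phi_\gamma^2}\ge0 .$$
By (\ref{Qreal}) and (\ref{phiQ}),
$k_\lambda(x,y)\le C\phi_\lambda(x)/\phi_\lambda(y)$. Iterating the Volterra
equation
$$k_\gamma(x,y)=k_{\lambda_1}(x,y)
+(\gamma-\lambda_1)\int_x^yk_{\lambda_1}(x,s)k_\gamma(s,y)r(s)\,ds$$
expresses $k_\gamma$ as a power series in $\gamma-\lambda_1$ with nonnegative
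coefficients. For $\gamma\in B$ we have $|\gamma-\lambda_1|\le\lambda-\lambda_1$,
and so $|k_\gamma|\le k_\lambda$. By (\ref{Fsmall}), the integral
$$W(x,\gamma):=\int_x^\infty k_\gamma(x,y)F(y,\gamma)r(y)\,dy$$
converges and is holomorphic in $B$. It satisfies $(\L-\gamma)W=F$ and
$|W|\le Ce^{-\kappa x}\phi_\lambda(x)$.

\smallskip
3. The function $U+W$ solves $\L\psi=\gamma\psi$ in $(R,\infty)$. It is square
integrable for every $\gamma\in B$, and it is holomorphic in $\gamma$. Suppose
that one of its components is not identically zero. For nonreal $\gamma$, this
component is a multiple of $\phi_\gamma$. Hence the Weyl--Titchmarsh function
$\phi_\gamma'(R)/\phi_\gamma(R)$ extends meromorphically to $B$, and the spectrum
of $H_R$ in $B$ is discrete \cite{Te}. This is false, since $\Lambda$ belongs to
the essential spectrum. Therefore $U=-W$, and
$$J(x,\gamma)\le Ce^{-\kappa x}\phi_\lambda(x)^2\qquad\hbox{for }\gamma\in B .$$

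Since $\oG(x,\lambda_1)\to1$, for large $x$ at least half of $Z(x,\lambda_1)$
comes from $|\tau|<\eta$, and these points $\lambda_1+i\tau$ lie in $B$. Thus
$Z(x,\lambda_1)\le Ce^{-\kappa x}\phi_\lambda(x)^2$. On the other hand,
$Y(x,\lambda_1)\ge Y(x,\lambda)=e^{o(x)}\phi_\lambda(x)^2$. This contradicts
Lemma \ref{l:conv} i).
\end{pf}

\section{Application: media with a Lyapunov exponent}

\begin{pf}[Proof of Theorem \ref{t:all}]
The last assertion follows from the first one and Theorem \ref{t:diss}. Assume
that $w^*[u]\le w_0$. Since $|u|\le Ce^{Ct-x}$, we then have
$\limsup X_\e(T)/T\le w_0$ for all $\e>0$. It remains to prove the lower bound.

\smallskip
1. Normalize $\phi_\gamma(R)=1$. By (\ref{phiQ}), the harmonic functions
$-x^{-1}\ln|\phi_\gamma(x)|$ are locally bounded in
$\{{\rm Re}\,\gamma>\Lambda_R\}$. Hence $\mu$ is real analytic in
$(\Lambda,\infty)$, and the convergence in (\ref{w0}) is locally uniform. As
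$\mu(\gamma)\le C\sqrt{1+\gamma}$, the function $\gamma/\mu(\gamma)$ is not
constant and has a largest minimum point $\gamma^*$. At this point
$\mu(\gamma^*)=\gamma^*/w_0$ and $\mu'(\gamma^*)=1/w_0$. By analyticity, there is
a compact interval $\Sigma\subset(\Lambda,\gamma^*)$, of positive length, on which
\begin{equation}\label{strict}
\mu(\sigma)<\sigma/w_0 .
\end{equation}
We choose the scaling of Section \ref{s:trunc} so that also $\gamma^*<1$.

\smallskip
2. Let $\sigma_0\in(\gamma^*,1)$. There is $w'>w_0$ such that
$\mu(\sigma)\le\sigma/w'$ in $(\sigma_0,2)$, and (\ref{slow}) holds for any
$w\in(w_0,w')$. By Lemma \ref{l:cont} and the uniform Lipschitz bound,
$M_u(x,\sigma)/(2x)\to-\mu(\sigma)$ for all $\sigma\in[\gamma^*,2)$.

Any subsequential limit of $M_u(x,\cdot)/(2x)$ in $(0,2)$ is convex and
nonpositive. It lies above its tangent line $-\sigma/w_0$ at $\gamma^*$. In
$(0,\gamma^*)$ it also lies below the chord from the origin, which is the same
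line. Therefore
\begin{equation}\label{linear}
M_u(x,\sigma)=-2\sigma x/w_0+o(x)\qquad\hbox{locally uniformly in }
\sigma\in(0,\gamma^*).
\end{equation}

\smallskip
3. Let $0<w<w_0$. Suppose that $|u|\le\e_0$ in $(0,T]\times[wT,\infty)$ for a
sequence of times $T\to+\infty$. The function $v=\chi(t-T)u$ is small in
$\{x>wT\}$, with $\sigma_-=\Lambda/2$ and with constants independent of $T$.
Moreover
$$\E+\big(Y_v^{1/2}-Y_u^{1/2}\big)^2\le CTe^{-2\sigma T}.$$
Fix $w<w_1<w_2<w_3<w_0$. For $wT<x\le w_3T$ and $\sigma$ in a neighbourhood of
$\Sigma$, (\ref{linear}) and Lemma \ref{l:conv} i) show that
$\E/Z_v\le e^{-\kappa T}$ and that
\begin{equation}\label{linearv}
\ln Z_v=-2\sigma x/w_0+o(T),\qquad M_v=-2\sigma x/w_0+o(T).
\end{equation}
The proof of Proposition \ref{p:decay} a), applied to $v$, gives $\oG\le C$ and
$\varrho\le C$ in $[w_1T,w_3T]$, and $\int_{w_1T}^{w_3T}\varrho^2\le C$.

\smallskip
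4. Test Lemma \ref{l:conv} ii) against a smooth cut-off function of $\sigma$. The
linear terms in (\ref{linearv}) do not contribute, so
$\int_\Sigma I\,d\sigma=o(T)$ uniformly in $x\in[w_1T,w_2T]$. Hence there is
$\sigma=\sigma_T\in\Sigma$ such that $\int_{w_1T}^{w_2T}(1+I)\,dx=o(T^2)$. By the
Cauchy--Schwarz inequality, $\int_{w_1T}^{w_2T}dx/(1+I)\to+\infty$. Then
(\ref{gronw}) shows that $\oG(x,\sigma_T)\to1$ uniformly in $x\in[w_2T,w_3T]$.
Integrating (\ref{rate}) over this interval gives
$$\ln Z_v(w_3T,\sigma_T)-\ln Z_v(w_2T,\sigma_T)
=-2\mu(\sigma_T)(w_3-w_2)T+o(T).$$
This contradicts (\ref{linearv}) and (\ref{strict}). Thus $X_\e(T)\ge wT$ for all
$\e\le\e_0$ and all large $T$. Since $w<w_0$ is arbitrary, the theorem follows.
\end{pf}

\end{document}
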